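\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,cite,enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\Bi}{\square^{-1}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title{The weak null conjecture for scalar quasilinear wave equations}
\author{Claude}
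\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the weak null condition does not imply small data global existence for a single wave equation in three space dimensions, and we identify the obstruction. For a scalar quasilinear equation which satisfies the weak null condition but not the null condition, the outcome is decided by the sign of the coefficient of $u^3$, a term that the asymptotic equation does not see. First, we prove global existence when this term is absent or defocusing. Next, when it is focusing, we show that generic solutions of size $\eps$ lose their decay at a time $T_\eps$ with $\log T_\eps\sim2(\gamma\eps)^{-1}\log(1/\eps)$, where $\gamma$ is computed from the radiation field of the data. Finally, we follow the solution beyond that time. This yields an explicit equation satisfying the weak null condition for which all sufficiently small multiples of any nonzero data lead to blowup.
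\end{abstract}

\maketitle
\tableofcontents
\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

\section{Introduction}

We study small solutions of a general scalar quasilinear wave equation in $\R^{1+3}_{t,x}$,
\begin{equation}\label{qwe}
\wt g^{\alpha\beta}(u,\pa u)\pa_\alpha\pa_\beta u=f(u,\pa u),\qquad (u,\pa_tu)|_{t=0}=\eps(\varphi_0,\varphi_1),
\end{equation}
where $\varphi_0,\varphi_1\in C_c^\infty(\R^3)$. Repeated Greek indices are summed from $0$ to $3$, and $\square=\pa_t^2-\Delta$. The functions $\wt g^{\alpha\beta}=\wt g^{\beta\alpha}$ and $f$ are smooth, with expansions
\begin{equation}\label{taylor}\begin{aligned}
\wt g^{\alpha\beta}\pa_\alpha\pa_\beta&=\square+\big(g^{\alpha\beta}u+g^{\alpha\beta\sigma}\pa_\sigma u+O(|u|^2+|\pa u|^2)\big)\pa_\alpha\pa_\beta,\\
f&=f^{\alpha\beta}\pa_\alpha u\,\pa_\beta u+\lambda u^3+O(|u|^4+|u|^2|\pa u|+|\pa u|^3).
\end{aligned}\end{equation}
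Thus we only exclude, as is customary, the quadratic terms $u^2$ and $u\,\pa u$.

The weak null conjecture asserts that small solutions are global whenever H\"ormander's asymptotic equation has global solutions of at most exponential growth. We prove that this is false for a scalar equation, and we determine which equations \eqref{qwe} satisfying the weak null condition have global decaying solutions. Apart from those satisfying the classical null condition, they are exactly the equations with $\lambda\le0$.

\subsection{Background}
John \cite{john} showed that small solutions of \eqref{qwe} may blow up. They always exist up to time $e^{c/\eps}$, by work of John and Klainerman \cite{jk} and Lindblad \cite{lind90}. Klainerman \cite{klai} and Christodoulou \cite{chri} proved global existence under the null condition. Their theorem allows arbitrary cubic terms, including $u^3$ with either sign; see \cite[Section 6.6]{horm}.

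Lindblad and Rodnianski \cite{lr1,lr2} introduced the weak null condition in their work on the Einstein equations, and asked whether it suffices for global existence. This became known as the weak null conjecture \cite{dp,keir}. It is stated for scalar equations, with arbitrary cubic terms, in \cite[Section 1.1]{yu1}. The basic scalar example is
\begin{equation}\label{lindeq}
\wt g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=0.
\end{equation}
Global existence for \eqref{lindeq} is due to Lindblad \cite{lind92,lind} and Alinhac \cite{alin}. Ding, Liu and Yin \cite{dly} allowed the metric to depend on $\pa u$, and Keir \cite{keir,keir2} treated large classes of systems. The behavior of solutions of \eqref{lindeq} near the light cone was described by Deng and Pusateri \cite{dp} and by Yu \cite{yu1,yu2}. Their behavior inside the cone was studied by Yu \cite{yu3} and by Luk, Oh and Yu \cite{loy}, who found that the late-time tail is a continuous superposition of decay rates.

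On the negative side, Kadar \cite{kadar} gave a system of three semilinear equations which satisfies the weak null condition but does not have small data global existence. He traced the failure to undifferentiated cubic terms, which act near timelike infinity. His construction needs several unknowns: for a semilinear equation \eqref{qwe}, the weak null condition is just the null condition. To our knowledge the scalar conjecture has remained open.

\subsection{Asymptotic equations}
Let $r=|x|$, $\omega=x/r$, $q=r-t$ and $\wh\omega=(-1,\omega)$, and put
\[
G(\omega)=g^{\alpha\beta}\wh\omega_\alpha\wh\omega_\beta,\qquad G_3(\omega)=g^{\alpha\beta\sigma}\wh\omega_\alpha\wh\omega_\beta\wh\omega_\sigma,\qquad F_2(\omega)=f^{\alpha\beta}\wh\omega_\alpha\wh\omega_\beta.
\]
The ansatz $u\approx\eps r^{-1}U(s,q,\omega)$ with $s=\eps\log t$ leads to H\"ormander's equation
\begin{equation}\label{asy}
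2U_{sq}=(GU+G_3U_q)U_{qq}-F_2U_q^2.
\end{equation}
The \emph{null condition} is $G\equiv G_3\equiv F_2\equiv0$. The \emph{weak null condition} requires that, for rapidly decaying data, \eqref{asy} have a global solution which grows at most exponentially in $s$, together with its derivatives. It is equivalent to
\begin{equation}\label{wnc}
G_3\equiv F_2\equiv0.
\end{equation}
Indeed, along the characteristics of \eqref{asy} we have $2\frac{d}{ds}U_q=-F_2U_q^2$. If $F_2=0$, we also have $2\frac d{ds}U_{qq}=GU_qU_{qq}+G_3U_{qq}^2$. So some solutions blow up unless \eqref{wnc} holds. If it holds, then $U_q$ is constant along characteristics and their spacing is proportional to $\exp(-GU_qs/2)$, so \eqref{asy} is solved explicitly; see \cite{yu1}. The coefficient $\lambda$ plays no role here.

Let $u_L$ be the free wave with data $(\varphi_0,\varphi_1)$, and let $F_0(q,\omega)=\lim_{r\to\infty}ru_L(r-q,r\omega)$ be its radiation field. It is smooth and compactly supported. The largest rates at which characteristics separate are
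\begin{equation}\label{gamma}
\gamma_\pm=\sup\big\{-\tfrac12G(\omega)\pa_qF_0(q,\omega):\ q\in\R,\ \pm G(\omega)>0\big\},\qquad\gamma=\max\{\gamma_+,\gamma_-\},
\end{equation}
where the supremum of the empty set is $0$.

\subsection{The main results}
Throughout, the data $(\varphi_0,\varphi_1)$ are fixed and $\eps>0$ is sufficiently small depending on them.

\begin{thm}\label{thm1}
Suppose that \eqref{qwe} satisfies the weak null condition and that $\lambda\le0$. Then it has a smooth solution for all $t\ge0$, and
\[
|u|\lesssim\eps(1+t)^{-1+C\eps}\log^4(2+t),\qquad|\pa u|\lesssim\eps(1+t)^{-1}.
\]
\end{thm}

For $\lambda>0$ the relevant time scale is given by
\begin{equation}\label{life}
\lim_{\eps\to0}\frac{\eps\log T_\eps}{\log(1/\eps)}=\frac2\gamma.
\end{equation}

\begin{thm}\label{thm2}
Suppose that \eqref{qwe} satisfies the weak null condition but not the null condition, and that $\lambda>0$.
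\begin{enumerate}[{\normalfont(i)}]
\item The data with $\gamma_+\ne\gamma_-$ form an open dense set. For such data there are times $T_\eps$ obeying \eqref{life} such that the solution is smooth on $[0,T_\eps]$ and
\[
\norm{u(T_\eps)}_{L^\infty}\ge T_\eps^{-1+\delta/2}.
\]
Here $\delta>0$ is an absolute constant.
\item Suppose that $G$ does not change sign. Then $\gamma_+\neq\gamma_-$ for all nonzero data. Moreover, there is $\delta_0>0$, depending only on the equation, with the following property. For any nonzero data, the supremum $T_\eps$ of the times up to which there is a smooth solution with $|u|<\delta_0$ is finite and obeys \eqref{life}.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm3}
Fix $b\in C_c^\infty((-1,1))$ with $b(0)=0$ and $b'(0)=1$. If the constant $c_0>0$ is small enough, depending only on $b$, then the equation
\begin{equation}\label{example}
\pa_t^2u-\big(1-c_0b(u)\big)\Delta u=u^3
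\end{equation}
satisfies the weak null condition, but has no global smooth solution with data $\eps(\varphi_0,\varphi_1)$ whenever $(\varphi_0,\varphi_1)\ne0$ and $\eps$ is small. The lifespan obeys \eqref{life} with $\gamma=\frac{c_0}2\max(-\pa_qF_0)$.
\end{thm}

\begin{rmk}
(1) Theorem \ref{thm3} disproves the conjecture as stated in \cite{yu1}. If either nonlinear term is removed from \eqref{example}, small solutions are global. So Lindblad's theorem, unlike the theorem of Klainerman and Christodoulou, is not stable under cubic perturbations.

(2) For $\lambda=0$, Theorem \ref{thm1} is close to the results of \cite{lind,dly,keir}. The new case is $\lambda<0$. There the cubic term is no longer a small perturbation after the time \eqref{life}, and we need a large data argument.

(3) In the classical blowup results it is $\eps\log T_\eps$ that has a finite limit \cite[Section 6.5]{horm}. The extra logarithm in \eqref{life} reflects a different mechanism, located in the interior of the light cone.

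(4) When $G$ changes sign we prove loss of decay, but not blowup. For general $\wt g$ and $f$ we do not follow the solution beyond the fixed amplitude $\delta_0$. We also do not address the version of the conjecture for systems with only differentiated semilinear terms \cite[Conjecture 5.3.2]{keir}.
\end{rmk}

\subsection{Idea of the proof}
Write $\square u=\lambda u^3+\cQ$ and $u=v+\lambda\Bi u^3$, where $\square v=\cQ$. In Section \ref{scone} we show that the solution can be continued, with good bounds on $v$, as long as $|u|\lesssim\eps t^{-1+\delta}$. This part follows the method of Lindblad \cite{lind} and uses Alinhac's ghost weight \cite{alin01}. It reduces matters to a semilinear problem in the interior, driven by $v$.

For $\lambda<0$ we bound $u$ polynomially in terms of $v$, by applying the argument of J\"orgens \cite{jorg} after a conformal inversion. This is done in Section \ref{sglobal}.

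The source $\cQ$ is concentrated near the cone, and its integral across the cone is proportional to $G\int U_q^2\,dq$, which grows like $e^{\gamma s}$. As a result $v$ has size about $\eps^2t^{-1+\gamma\eps}$ in the interior. We prove this in Section \ref{sint}. For \eqref{lindeq}, interior formulas of this kind were obtained in \cite{yu3,loy}. Since $\square u=u^3$ is invariant under $u\mapsto\ell u(\ell t,\ell x)$, the cubic term becomes important when $tv\approx1$, which is the time \eqref{life}. In Section \ref{sloss} a comparison argument in the manner of Keller \cite{kell} shows that decay then fails.

The main difficulty is to pass from $|u|\approx t^{-1+\delta}$ to blowup. The quasilinear term destroys the positivity of the fundamental solution, and there is no conserved energy. We can treat it as an error only if we know the rate at which $u$ grows. Caffarelli and Friedman \cite{cf} obtained such rates for semilinear equations from monotonicity in $t$. Our solution is not monotone in $t$. However, we show that it is monotone along the conformal vector field $(t^2+r^2)\pa_t+2tr\pa_r$. This gives a lower bound on $\Delta u$, and hence the inequality $\Lambda'\ge\frac23\Lambda^2$ for $\Lambda=\max_xu$. Any constant larger than $\frac12$ in this inequality makes the lower bound on $\Delta u$ self-improving. Section \ref{sblow} carries this out.

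\section{Preliminaries}\label{spre}

\subsection{Notations}
We assume \eqref{wnc} from now on. Let the data be supported in $|x|\le R$, with $R\ge1$. We translate time so that they are posed at $t=2R$. Then $u$ is supported in $\{q\le-R\}$, and all estimates refer to this region. There $|q|=t-r\geq1$. We write $\tau^2=t^2-r^2$, $\pa_q=\frac12(\pa_r-\pa_t)$ and $\pb_i=\pa_i+\omega_i\pa_t$. Spatial derivatives are denoted by $\nabla$, the $L^2(\R^3)$ norm by $\norm\cdot$, and the positive and negative parts of $\phi$ by $\phi_\pm\ge0$.

Unless stated otherwise, constants may depend on the equation and the data, but not on $\eps$ or on the time interval. We fix
\[
N=10^4,\qquad\eta=\frac1{100},\qquad\delta=\frac{\eta}{6(N+1)^2}.
\]

\subsection{Commuting vector fields}
Let $Z$ denote a translation, a rotation, a Lorentz boost or the scaling field. We write $Z^{\le n}\phi$ for the collection of all $Z^I\phi$ with $|I|\le n$. We have $\square Z^I=\wh Z^I\square$, where $\wh Z=Z+2$ for the scaling field and $\wh Z=Z$ otherwise. The following facts are standard \cite[Chapter VI]{horm}:
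\begin{gather}
|\pa^k\phi|\lesssim|q|^{-k}|Z^{\le k}\phi|,\qquad|\pb\phi|\lesssim t^{-1}|Z^{\le1}\phi|,\qquad t|q|^{1/2}|\phi|\lesssim\norm{Z^{\le2}\phi(t)},\label{vf}\\
\begin{aligned}
|f^{\alpha\beta}\pa_\alpha\phi\,\pa_\beta\psi|&\lesssim|\pb\phi||\pa\psi|+|\pa\phi||\pb\psi|,\\
|g^{\alpha\beta\sigma}\pa_\sigma\phi\,\pa_\alpha\pa_\beta\psi|&\lesssim|\pb\phi||\pa^2\psi|+|\pa\phi||\pb\pa\psi|.
\end{aligned}\label{null}
\end{gather}
Moreover, $Z$ applied to a null form is a sum of null forms.

For $T'\ge20R$, the slab $T'/2\le t\le T'$ is covered with bounded overlap by the \emph{boxes} $\{r\le3t/4\}$ and $\{Q\le|q|\le2Q\}$, where $Q=2^{-j}T'/8\ge R/2$ and $j\geq0$. Use the coordinates $(t,x)/T'$ on the first box and $(t/T',q/Q,\omega)$ on the others. The boxes then become fixed compact domains, on which the fields $Z$ are uniformly smooth and uniformly span the tangent space. Hence the Gagliardo--Nirenberg and Moser inequalities hold on each box, with uniform constants:
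\begin{align}
\norm{Z^{\le j}\phi}_{L^\infty}&\lesssim\norm\phi_{L^\infty}^{1-j/n}\norm{Z^{\le n}\phi}_{L^\infty}^{j/n},&&j\le n,\label{gn}\\
\Big\lVert\prod_iZ^{I_i}\phi_i\Big\rVert_{L^2}&\lesssim\sum_i\norm{Z^{\le n}\phi_i}_{L^2}\prod_{j\ne i}\norm{\phi_j}_{L^\infty},&&\sum_i|I_i|\le n.\label{moser}
\end{align}

\subsection{Several pointwise bounds}
Let $\Bi F$ be the solution of $\square\phi=F$ with zero data at $t=2R$. This operator has a positive kernel. By Kirchhoff's formula, $\Bi F(t,x)$ lies between $\int(t-t')\inf F\,dt'$ and $\int(t-t')\sup F\,dt'$, where the extrema are taken on the section at time $t'$ of the backward cone from $(t,x)$. In particular we have the comparison principle of \cite{kell}: if, in a backward light cone,
\begin{equation}\label{keller}
u\ge y+\square^{-1}_{\rm base}u^3\quad\text{for a constant }y>0,
\end{equation}
where $\square^{-1}_{\rm base}$ has zero data on the base of the cone, then $u$ cannot stay continuous for a time $2/y$. Indeed, the solution of $Y''=Y^3$ with data $(y,0)$ blows up before that time.

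Writing the source point as $(t',x')=(r'-q',r'\omega)$ and integrating the kernel in $r'$, we get
\begin{equation}\label{kernel}
\Bi F(t,x)=\frac1{4\pi}\int_{\Sp}\int_q^{-R}\frac{r'^2F(r'-q',r'\omega)}{t+q'-x\cdot\omega}\,dq'\,d\omega,\qquad r'=\frac{(t+q')^2-r^2}{2(t+q'-x\cdot\omega)}.
\end{equation}
If $|F|\le\bar F(\xi_-,\xi_+)$ with $\xi_\pm=t\pm r$, the formula for radial waves gives John's estimate
\begin{equation}\label{john}
|\Bi F|(t,x)\lesssim\frac1r\int_{t-r}^{t+r}\int_R^{t-r}\xi_+\bar F(\xi_-,\xi_+)\,d\xi_-\,d\xi_+.
\end{equation}
Let $m=t^{-1}(t/|q|)^{1/10}$. For $k\ge-1$ and $0\le l\le1/10$, \eqref{john} yields
\begin{equation}\label{john2}
\Bi(t^{-2}|q|^{-3/2})\lesssim t^{-1}\log\frac{2t}{|q|},\qquad\Bi(m^3)\lesssim t^{-1},\qquad\Bi(m^2t^k|q|^{-l})\lesssim t^k|q|^{-l}.
\end{equation}
Increasing functions of $t$, such as $t^{C\eps}$, may always be pulled out of $\Bi$.

\begin{lem}\label{labs}
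Let $\phi\ge0$ be continuous on $\{t\le T',\ R\le|q|\le Q\}$, and let $\mu\ll1$.
\begin{enumerate}[{\normalfont(a)}]
\item If $\phi\le\mu m+\Bi\phi^3$, then $\phi\le2\mu m$ and $\Bi\phi^3\lesssim\mu^3/t$.
\item If $\phi\le\phi_0+\Bi(\mu m^2\phi)$, where $\phi_0$ is a multiple of $t^k|q|^{-l}$ with $k,l$ as above, then $\phi\le2\phi_0$.
\end{enumerate}
\end{lem}
\begin{proof}
The region contains the past of each of its points within $\{q\le-R\}$. Now use \eqref{john2}, with a continuity argument in $t$ for (a), and taking the supremum of $\phi/\phi_0$ for (b).
\end{proof}

\section{Estimates near the Light Cone}\label{scone}

In this section $\lambda$ is arbitrary. Fix $M$ with $t|u_L|+\norm{\pa Z^{\le N}u_L(t)}\le M/2$. Put $\cQ=\square u-\lambda u^3$, and let $v$ solve $\square v=\cQ$ with the same data as $u$. Thus
\begin{equation}\label{duh}
u=v+\lambda\Bi u^3.
\end{equation}

\begin{prop}\label{pcone}
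Let $u$ be a smooth solution on $[2R,T]$ with
\begin{equation}\label{boot}
|u|\le M\eps t^{-1+\delta}.
\end{equation}
If $\eps\ll1$, then on this interval
\begin{gather}
\norm{\pa Z^{\le N}u(t)}\le M\eps t^\eta,\label{en}\\
|\pa u|\lesssim\eps t^{-1},\qquad|\pa Z^{\le20}u|+|q|^{-1}|Z^{\le20}u|\lesssim\eps t^{-1+C\eps}|q|^{-3/4},\label{sharp}\\
|Z^{\le19}\cQ|\lesssim\eps^2t^{-2+C\eps}|q|^{-3/2},\qquad|Z^{\le19}v|\lesssim\eps t^{-1+C\eps}.\label{vest}
\end{gather}
\end{prop}

Let $T_*$ be the supremum of the times $T$ for which there is a smooth solution satisfying \eqref{boot}. By the proposition and the local existence theory, if $T_*<\infty$ then the solution extends past $T_*$ and
\begin{equation}\label{Tstar}
\max|u(T_*)|=M\eps T_*^{-1+\delta}.
\end{equation}
By local uniqueness, any smooth solution with the same data agrees with this one up to $T_*$.

On any fixed time interval we have $u=\eps u_L+O(\eps^2)$ in every $C^k$. Hence $T_*\to\infty$ as $\eps\to0$, and we only need to prove our estimates for large $t$. For the same reason, to improve \eqref{boot} or \eqref{en} it suffices to prove it with a smaller power of $t$ and an arbitrary constant.

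\subsection{Setup}
By continuity we may assume \eqref{en}. From \eqref{vf} and an integration in $r$ we get $|Z^{\le N-2}u|\lesssim\eps t^{-1/2+\eta}$. Interpolating with \eqref{boot} by means of \eqref{gn},
\begin{equation}\label{weak}
|Z^{\le30}u|\lesssim\eps t^{-1+\eta}.
\end{equation}
By \eqref{taylor}, \eqref{vf} and \eqref{null}, it follows that
\begin{equation}\label{Nest}
\cQ=-g^{\alpha\beta}u\,\pa_\alpha\pa_\beta u+\cN,\qquad|Z^{\le25}\cN|\lesssim\eps^2t^{-3+4\eta}|q|^{-1}.
\end{equation}

Let $\chi$ be smooth, with $\chi=0$ on $[0,1/2]$ and $\chi=1$ on $[3/4,\infty)$. Define
\[
\kappa=-\tfrac12G(\omega)\chi(r/t)u,\qquad L=\pa_t+(1+\kappa)\pa_r.
\]
Let $p$ be the function with $Lp=0$ and $p=q$ for $r\le t/2$. Then $-t\le p\le-R$, with $p=-R$ on $q=-R$. In the coordinates $(t,p,\omega)$ we have $L=\pa_t$ and $Lq=\kappa$. The Jacobian $J=\pa q/\pa p=1/p_r$ satisfies $L\log J=\kappa_r$. By \eqref{boot}, $|q-p|\lesssim\eps t^\delta$. So $r\ge3t/4$ when $t\ge8|p|$, while $|p|\sim|q|\sim t$ when $t\le8|p|$.

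Where $r\ge3t/4$, writing $\square$ in polar coordinates and using \eqref{vf} gives, for any $\phi$,
\begin{equation}\label{transp}
2L\pa_q(r\phi)=-r\big(\square+g^{\alpha\beta}u\,\pa_\alpha\pa_\beta\big)\phi+O\big(t^{-1}|Z^{\le2}\phi|+|u||Z^{\le1}\pa\phi|\big).
\end{equation}
The error is a linear combination of the displayed quantities, with coefficients that stay bounded when we apply the fields $Z$.

\subsection{Pointwise bounds}

\begin{lem}\label{lchar}
We have $t^{-C\eps}\le J\le t^{C\eps}$ and $t^{-C\eps}\le q/p\le t^{C\eps}$. Moreover,
\begin{gather}
|\pa u|\lesssim\eps t^{-1}|p|^{-3/4},\qquad|\pa^2u|\lesssim\eps t^{-1}J^{-1}|p|^{-7/4},\label{d1d2}\\
|\pa_p\log J|\lesssim\eps|p|^{-7/4}\log t,\qquad J\,dp=dr-(1+\kappa)dt+\vartheta,\label{dp}
\end{gather}
where $\vartheta$ is an angular one-form with $|\vartheta|\lesssim\eps t^{-1+\eta}$.
\end{lem}
\begin{proof}
Let $W=\pa_q(ru)$. By \eqref{weak}, \eqref{Nest} and \eqref{transp},
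\begin{equation}\label{LW}
|LW|+|q||\pa_rLW|\lesssim\eps t^{-2+4\eta}\qquad\text{for }t\ge8|p|.
\end{equation}
Integrate from $t=8|p|$, where \eqref{weak} bounds $W$. We get $|W|\lesssim\eps|p|^{-1+4\eta}$. Since $t|\pa u|\lesssim|W|+|Z^{\le1}u|$, the first bound in \eqref{d1d2} holds for $t\ge8|p|$. For $t\le8|p|$ it follows from \eqref{weak}. Thus $|\kappa_r|\lesssim\eps/t$, which gives the bounds on $J$. Those on $q/p$ follow from $|q|-R=\int_p^{-R}J\,dp'$.

Next, $L\pa_pW=J\pa_rLW$, so \eqref{LW} gives $|\pa_pW|\lesssim\eps|p|^{-7/4}$. As $t|\pa^2u|\lesssim J^{-1}|\pa_pW|+|Z^{\le1}\pa u|$ for $t\ge8|p|$, we obtain the second bound in \eqref{d1d2} in the same way. The function $\kappa_{rr}$ obeys the same bound as $\pa^2u$, and $L\pa_p\log J=J\kappa_{rr}$. This proves the first part of \eqref{dp}. Finally, differentiating $Lq=\kappa$ in $\omega$ at fixed $(t,p)$ and using Gronwall's inequality gives $|\pa_\omega q|\lesssim\eps t^\eta$, which is the second part.
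\end{proof}

Let $h(I)$ be the number of factors in $Z^I$ that are not translations, and order the pairs $(n,h)$ lexicographically. Given $(n,h)$, let $\Phi$ collect the functions $Z^Iu$ with $|I|=n$ and $h(I)\le h$. Let $\Psi$ collect those with $(|I|,h(I))<(n,h)$. Put
\[
D_j=|\pa Z^{\le j}u|+|q|^{-1}|Z^{\le j}u|,\qquad\mathcal M_n=\sum_{j,k\le n-1,\ j+k\le n+1}D_jD_k.
\]
For a component $Z^Iu$ of $\Phi$ we have
\[
\big(\square+g^{\alpha\beta}u\,\pa_\alpha\pa_\beta\big)Z^Iu=\mathcal S_I+\wh Z^I(\lambda u^3+\cN).
\]
Here $\mathcal S_I$ is a linear combination of terms $Z^{I_1}u\,\pa^2Z^{I_2}u$ with $|I_1|+|I_2|\le n$ and $|I_2|<n$.

\begin{lem}\label{lcomm}
The estimate \eqref{sharp} holds, and for $1\le n\le N$,
\begin{equation}\label{S}
|\mathcal S_I|\lesssim|\pa^2u||\Phi|+\eps t^{-1}|\pa\Phi|+\eps t^{-1+C\eps}|\pa\Psi|+\mathcal M_n.
\end{equation}
\end{lem}
\begin{proof}
We first derive \eqref{S}, assuming \eqref{sharp} up to order $\min\{1,n-1\}$. The terms with $|I_1|=n$ are bounded by $|\pa^2u||\Phi|$. Those with $|I_1|\le n-1$ and $|I_2|\le n-2$ are bounded by $\mathcal M_n$, using \eqref{vf}. Let $|I_2|=n-1$. Translations commute with $\pa$ and $\square$, so either $Z^{I_1}$ is a translation, or $h(I_2)<h$. In the first case we get $\eps t^{-1}|\pa\Phi|$. In the second case
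\[
|Z^{I_1}u|\lesssim\eps t^{-1+C\eps}|q|^{1/4},\qquad|\pa^2Z^{I_2}u|\lesssim\min\big\{|\pa\Psi|,\ |q|^{-1}(|\pa\Phi|+|\pa\Psi|)\big\}.
\]
Use the first entry of the minimum when $|q|\le t^{2C\eps}$, and the second otherwise. This gives \eqref{S}.

We now prove \eqref{sharp} by induction on $(n,h)$ with $n\le20$. The bound on $Z^Iu$ follows from that on $\pa Z^Iu$ by integrating in $r$. The case $n=0$ is contained in Lemma \ref{lchar}. For $n\ge1$, let $Y(t)=\sup_xt|p|^{3/4}J|\pa\Phi|$. Integrating in $p$ gives $t|\Phi|\lesssim Y|p|^{1/4}$. By \eqref{transp}, \eqref{S}, \eqref{d1d2} and the induction hypothesis, for $t\ge8|p|$ we have
\[
|p|^{3/4}\big|L\big(J\pa_q(r\Phi)\big)\big|\lesssim\eps t^{-1}Y+\eps^2t^{-1+C\eps}+\eps|p|^{3/4}t^{-2+5\eta}.
\]
Integrate from $t=8|p|$, and use \eqref{weak} for $t\le8|p|$ and for the tangential derivatives. We get $Y(t)\lesssim\eps t^{C\eps}+\int_{2R}^t\eps Y\,dt'/t'$. Hence $Y\lesssim\eps t^{C\eps}$.
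\end{proof}

The bound on $\cQ$ in \eqref{vest} follows from \eqref{sharp} and \eqref{Nest}. The bound on $v$ then follows from \eqref{john2}, since $\eps\log(2t)\lesssim t^\eps$ and free waves with data $O(\eps)$ supported in $|x|\le R$ are $O(\eps/t)$.

\subsection{Energy estimates and Poincar\'e's lemma}

\begin{lem}\label{lenergy}
Let $\Phi$ be smooth, vector-valued and supported in $q\le-R$. If
\begin{equation}\label{enhyp}
|\wt g^{\alpha\beta}\pa_\alpha\pa_\beta\Phi|\lesssim\eps t^{-1}|\pa\Phi|+|\pa^2u|\big(|\Phi|+|\pb\Phi|\big)+H,
\end{equation}
then $\norm{\pa\Phi(t)}\lesssim t^{C\eps}\big(\norm{\pa\Phi(2R)}+\int_{2R}^t\norm{H}\,dt'\big)$.
\end{lem}
\begin{proof}
Let $w=\exp(C_0\eps|p|^{-1/2}\log t)$, with $C_0$ large. Then $1\le w\le t^{C_0\eps}$. By \eqref{dp}, the function $\varpi=r^2w/J$ is increasing in $p$. Since $|p|^{-2}=\pa_p|p|^{-1}$, integration by parts gives $\int|p|^{-2}|\Phi|^2\varpi\,dp\le2\int|p|^{-1}|\Phi||\pa_p\Phi|\varpi\,dp$. This yields the Poincar\'e inequality
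\begin{equation}\label{poin}
\int J^{-2}|p|^{-2}|\Phi|^2w\,dx\le4\int|\pa_r\Phi|^2w\,dx.
\end{equation}

For a component $\phi$ of $\Phi$, let $P^\alpha=2\wt g^{\alpha\beta}\phi_\beta\phi_t-\delta_0^\alpha\wt g^{\mu\nu}\phi_\mu\phi_\nu$. Then $P^0\sim|\pa\phi|^2$. With $\mathcal T_i=\pa_i-(p_i/p_t)\pa_t$, we have
\begin{align*}
\pa_\alpha P^\alpha&=2\phi_t\wt g^{\alpha\beta}\phi_{\alpha\beta}+2(\pa_\alpha\wt g^{\alpha\beta})\phi_\beta\phi_t-(\pa_t\wt g^{\mu\nu})\phi_\mu\phi_\nu,\\
P^\alpha p_\alpha&=p_t^{-1}\wt g^{\alpha\beta}p_\alpha p_\beta\,\phi_t^2-p_t\,\wt g^{ij}\mathcal T_i\phi\,\mathcal T_j\phi.
\end{align*}
By \eqref{dp} and \eqref{wnc}, we have $-p_t\sim J^{-1}$, $\mathcal T_i=\pb_i+O(t^{-1+\eta})\pa_t$, and
\[
J^2\wt g^{\alpha\beta}p_\alpha p_\beta=2\kappa+Gu+O(t^{-2+4\eta})=(1-\chi)Gu+O(t^{-2+4\eta}).
\]
Recall that $|p|\sim t$ where $\chi\ne1$, and that $(\wt g^{ij})$ is negative definite. Therefore
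\[
P^\alpha w_\alpha\le C\eps t^{-1}w|\pa\phi|^2-c\,C_0\eps(\log t)J^{-1}|p|^{-3/2}w|\mathcal T\phi|^2.
\]
Since $G_3\equiv0$, the last two terms in $\pa_\alpha P^\alpha$ are $O(\eps t^{-1}|\pa\phi|^2+|\pa^2u||\pb\phi||\pa\phi|)$.

Now integrate $\pa_\alpha(wP^\alpha)$ in $x$ and sum over the components. By \eqref{d1d2} and \eqref{poin}, the term $|\pa^2u||\Phi|$ contributes at most $C\eps t^{-1}\int w|\pa\Phi|^2dx$. Also
\[
|\pa^2u||\pb\Phi||\pa\Phi|\lesssim\eps J^{-1}|p|^{-3/2}|\mathcal T\Phi|^2+\eps t^{-1}|\pa\Phi|^2,
\]
and the first term on the right is absorbed for large $C_0$. Thus $E=\sum\int wP^0dx$ satisfies $E'\le C\eps t^{-1}E+CE^{1/2}\norm{w^{1/2}H}$, and the lemma follows.
\end{proof}

\subsection{Continuity argument}
It remains to improve \eqref{en}. We claim that at the $j$-th pair $(n,h)$, with $h\le n\le N$, we have $\norm{\pa\Phi}\lesssim\eps t^{3j\delta}$. There are at most $(N+1)^2$ pairs, so this gives \eqref{en} with $t^{\eta/2}$ and finishes the proof of Proposition \ref{pcone}.

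For $n=0$, apply Lemma \ref{lenergy} with $H=|u|^3$, for which $\norm H\lesssim\eps^3t^{-3/2+3\delta}$. Let $n\ge1$, and commute \eqref{qwe} with $Z^I$. The term $g^{\alpha\beta}u\,\pa_\alpha\pa_\beta u$ produces $\mathcal S_I$.

The quadratic null forms produce terms $\pa Z^{I_1}u\,\pa Z^{I_2}u$ and $\pa Z^{I_1}u\,\pa^2Z^{I_2}u$, with $|I_2|<n$ in the latter. Those of the first type are bounded by $\eps t^{-1}|\pa\Phi|+\mathcal M_n$. For the second type we distinguish the same cases as in Lemma \ref{lcomm}. When $|I_1|=n$, or when $|I_2|=n-1$ and $Z^{I_1}$ is a translation, the coefficients are the original ones and \eqref{null} gives the bound $|\pa^2u||\pb\Phi|+\eps t^{-1}|\pa\Phi|$. The remaining cases are bounded by $\eps t^{-1+C\eps}|\pa\Psi|+\mathcal M_n$. So \eqref{enhyp} holds with
\[
H=\eps t^{-1+C\eps}|\pa\Psi|+\mathcal M_n+|Z^{\le n}(u^3)|+|\mathcal C|,
\]
where $\mathcal C$ comes from the remainders in \eqref{taylor}.

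We estimate $H$ in $L^2_{t,x}$ on a slab $t\sim T'$, one box at a time. The proof of \eqref{poin} also gives $\norm{|q|^{-1}\phi}\le2\norm{\pa_r\phi}$, so $\norm{D_k}\lesssim\norm{\pa Z^{\le k}u}$. Apply \eqref{moser} to the functions entering $D_2$, and use \eqref{sharp}. This gives
\[
\norm{\mathcal M_n}_{L^2_{t,x}}\lesssim\eps T'^{-1+C\eps}\norm{\pa\Psi}_{L^2_{t,x}}.
\]
Next, $\norm{Z^{\le n}u}\lesssim t\norm{\pa Z^{\le n-1}u}$. So \eqref{moser} and \eqref{boot} give
\[
\norm{Z^{\le n}(u^3)}_{L^2_{t,x}}\lesssim\eps^2T'^{-1+2\delta}\norm{\pa\Psi}_{L^2_{t,x}}.
\]
Finally, each term of $\mathcal C$ has a bounded coefficient and at least three factors. Either one factor is differentiated or there are at least four. Hence \eqref{moser} and \eqref{weak} give $\norm{\mathcal C}_{L^2_{t,x}}\lesssim\eps^2T'^{-2+3\eta}\norm{D_n}_{L^2_{t,x}}$. By \eqref{en}, $\norm{\mathcal C}$ is integrable in time.

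Summing over dyadic slabs and using the induction hypothesis, we obtain $\int_{2R}^t\norm H\,dt'\lesssim\eps t^{(3j-1)\delta}$. The claim follows from Lemma \ref{lenergy}. \qed

\section{Global Existence}\label{sglobal}

Theorem \ref{thm1} follows from Proposition \ref{pcone} and the next result, which improves \eqref{boot} and so shows that $T_*=\infty$.

\begin{prop}
If $\lambda\le0$, then under \eqref{boot} we have $|u|\lesssim\eps t^{-1+C\eps}\log^4t$.
\end{prop}
\begin{proof}
For $\lambda=0$ this follows from \eqref{vest}. Let $\lambda<0$. We use the inversion $(\tilde t,\tilde x)=(-t,x)/\tau^2$ and write $\tilde\phi=\tau^2\phi$. It maps backward light cones to backward light cones, with $\tilde t\pm\tilde r=-1/\xi_\pm$. We have
\[
\wt\square(\tilde u-\tilde v)=\lambda\tilde u^3,\qquad\pa_{\tilde t}=K:=(t^2+r^2)\pa_t+2tr\pa_r.
\]
Since $K$ is a combination of the fields $Z$ with coefficients $t$ and $x_i$, the operator
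\begin{equation}\label{Khat}
\wh K\phi:=K\phi+2t\phi=\tau^{-2}K(\tau^2\phi)\qquad\text{satisfies}\qquad|\wh K^j\phi|\lesssim t^j|Z^{\le j}\phi|.
\end{equation}

Fix $(t,x)$, and let $\cP$ be its causal past within $\{t'\ge2R,\ q'\le-R\}$. Put $Q=t-r$ and $\mu=\eps t^{C\eps}$. On $\cP$ we have $\xi_-\le Q$ and $\xi_+\le2t$. By \eqref{vest},
\[
|\tilde v|\lesssim\mu Q,\qquad|\pa_{\tilde t}\tilde v|\lesssim\mu\,\xi_-\xi_+\qquad\text{on }\cP.
\]
Let $\cF$ be the supremum of $\int\tilde u^4d\tilde x$ over the intersections of $\cP$ with backward light cones whose vertex lies in $\cP$ or on the time axis. The current with density $\frac12|\tilde\pa(\tilde u-\tilde v)|^2+\frac{|\lambda|}4\tilde u^4$ has divergence $|\lambda|\tilde u^3\pa_{\tilde t}\tilde v$. Its flux through any backward cone controls $\int\tilde u^4d\tilde x$, and its initial flux is $O(\eps^4)$. Hence
\[
\cF\lesssim\eps^4+\int_{\cP}|\tilde u|^3|\pa_{\tilde t}\tilde v|\,d\tilde x\,d\tilde t.
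\]
Foliate $\cP$ by the backward cones $\xi_+=\text{const}$. Then $d\tilde t\,d\tilde x=\xi_+^{-2}d\xi_+\,d\tilde x$, and on each leaf $d\tilde x\le\xi_-^{-4}d\xi_-d\omega$. So the $L^4$ norm of $\pa_{\tilde t}\tilde v$ on a leaf is $\lesssim\mu\,\xi_+Q^{1/4}$. H\"older's inequality gives $\cF\lesssim\eps^4+\cF^{3/4}\mu Q^{1/4}\log t$, that is,
\[
\cF\lesssim Q\mu^4\log^4t.
\]

Now apply Kirchhoff's formula to $\tilde u-\tilde v$ at any point of $\cP$, and split the cone at distance $\ell$ from its vertex. By H\"older's inequality,
\[
|\tilde u-\tilde v|\lesssim(\cF\ell)^{1/2}\sup_{\cP}|\tilde u|+\cF^{3/4}\ell^{-1/4}.
\]
Taking $\ell=c/\cF$ with $c$ small, we get $\sup_\cP|\tilde u|\lesssim\mu Q+\cF$. Since $\tau^2\ge tQ$ at $(t,x)$, it follows that $|u(t,x)|\lesssim t^{-1}(\mu+\mu^4\log^4t)$.
\end{proof}

\section{The Asymptotic Profile in the Interior}\label{sint}

Here we find the leading part of $v$. For $\omega\in\Sp$, put
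\[
r_*=r_*(t,x,\omega)=\frac{\tau^2}{2(t-x\cdot\omega)}\in\Big[\frac{t-r}2,\frac{t+r}2\Big].
\]

\begin{prop}\label{pint}
Assume \eqref{boot} on $[2R,T]$. There are continuous functions $A,J_0$ of $(p,\omega)\in[-T/8,-R]\times\Sp$ with the following properties. We have $|A|\lesssim\eps|p|^{-3/4}$ and $J_0=1+O(\eps)$, and $A=\eps\pa_qF_0+o(\eps)$ uniformly as $\eps\to0$ and $T\to\infty$. With $a=-GA/2$, the function
\begin{equation}\label{vbar}
\bar v(t,x)=\frac1{4\pi}\int_{\Sp}\int_{-T/8}^{-R}G\,A^2J_0\,\frac{r_*^{\,a}}{t-x\cdot\omega}\,dp\,d\omega
\end{equation}
satisfies
\begin{equation}\label{err}
|v-\bar v|+t^{-1}|\wh K(v-\bar v)|\lesssim\cE:=\eps t^{-1+C\eps}|q|^{-1/10}.
\end{equation}
Moreover, $\wh K\bar v$ is obtained from \eqref{vbar} by inserting the positive factor $2(1+a)r_*$.
\end{prop}
\begin{proof}
\emph{Step 1: the profile on the cone.} Let $A(p,\omega)$ be the value of $W$ at $(T,p,\omega)$. By \eqref{LW}, for $8|p|\le t\le T$ we have $W=A+O(\eps t^{-1+4\eta})$, and so $\kappa_r=a/t+O(\eps t^{-2+4\eta})$. Let $J_0$ be the value of $Jt^{-a}$ at $t=T$. Integrating $L\log J=\kappa_r$, we find
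\begin{equation}\label{WJ}
W=A+O(\eps t^{-1+4\eta}),\qquad J=J_0t^a\big(1+O(\eps t^{-1+4\eta})\big),\qquad8|p|\le t\le T.
\end{equation}
At $t=8|p|$ both $\log J$ and $a\log t$ are $O(\eps)$, so $J_0=1+O(\eps)$. For bounded $p$, evaluate \eqref{WJ} at a large fixed time, where $u=\eps u_L+O(\eps^2)$. For large $|p|$, use $|A|\lesssim\eps|p|^{-3/4}$. This shows that $A=\eps\pa_qF_0+o(\eps)$.

\emph{Step 2: the action of $\wh K$.} A direct computation gives $K\big((t-x\cdot\omega)/\tau^2\big)=-1$, that is, $Kr_*=2r_*^2$. Since $\tau^2r_*^a/(t-x\cdot\omega)=2r_*^{1+a}$, the last assertion follows from \eqref{Khat}. We also have
\begin{equation}\label{angint}
\int_{\Sp}\frac{d\omega}{t-x\cdot\omega}\lesssim t^{-1}\log\frac{2t}{|q|}.
\end{equation}
Hence $|\wh K^j\bar v|\lesssim\eps t^{j-1+C\eps}$ for $j\le2$. The same bounds hold for $v$. In particular, \eqref{err} holds for bounded $|q|$.

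\emph{Step 3: the estimate for $v-\bar v$.} Let $|q|$ be large. The free part of $v$ vanishes there, so $v=\Bi\cQ$. Put $Q=|q|^{1/2}$. We call an error negligible if it is $O(\eps t^{-1+C\eps}|q|^{-1/4})$. By \eqref{vest} and \eqref{john}, the part of \eqref{kernel} with $|q'|\ge Q$ is negligible.

For $|q'|\le Q$, the denominator in \eqref{kernel} is $(t-x\cdot\omega)(1+O(Q^{-1}))$, and the time of the source point is $r_*(1+O(Q^{-1}))$. By \eqref{vest} we may move the source point along $\pa_t+\pa_r$ to the time $r_*$. Using \eqref{angint}, we find that up to a negligible error
\[
v=\frac1{4\pi}\int_{\Sp}\frac{n(\omega)}{t-x\cdot\omega}\,d\omega,\qquad n(\omega)=\int_{-Q}^{-R}(r'^2\cQ)\big|_{t'=r_*}\,dq'.
\]
By \eqref{Nest} and \eqref{weak}, the integrand equals $-G\,r'u\,\pa_rW+O(\eps^2r_*^{-1+4\eta}|q'|^{-1})$. Integrate by parts, using \eqref{sharp} for the boundary term and $\pa_r(ru)=W+O(|Z^{\le1}u|)$. We obtain
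\[
n=G\int_{-Q}^{-R}W^2\,dq'+O(\eps^2t^{C\eps}|q|^{-1/4}).
\]
Now substitute $dq'=J\,dp$. The range of $p$ is $[-P,-R]$, where $Qr_*^{-C\eps}\le P\le Qr_*^{C\eps}\le r_*/8$. So \eqref{WJ} applies. The integral of $A^2J_0r_*^a$ over $|p|\ge P$ is $O(\eps^2t^{C\eps}P^{-1/2})$. Hence $n=G\int_{-T/8}^{-R}A^2J_0r_*^a\,dp+O(\eps^2t^{C\eps}|q|^{-1/4})$, and $v-\bar v$ is negligible.

\emph{Step 4: the estimate for $\wh K(v-\bar v)$.} Follow the flow of $K$ backward from $(t,x)$ for a parameter length $c/t$. Since $K\xi_\pm=\xi_\pm^2$, both $t$ and $|q|$ stay comparable to their initial values. Apply the one-dimensional interpolation inequality to $\tau^2(v-\bar v)$ on this arc, using Step 3 for the function and Step 2 for its second derivative. We get $|\wh K(v-\bar v)|\lesssim\eps t^{C\eps}|q|^{-1/8}$.
\end{proof}

\section{Loss of Decay}\label{sloss}

From now on $\lambda>0$ and $G\not\equiv0$. Multiplying $u$ by a constant does not change $GF_0$, and changing its sign exchanges $\gamma_+$ and $\gamma_-$. So when $\gamma_+\neq\gamma_-$ we may assume that
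\[
\lambda=1,\qquad\gamma=\gamma_+>\gamma_-.
\]
Fix a small $\theta>0$, and define $t_\pm$ and $\cP$ by
\[
\eps\log t_\pm=\frac{2\pm\theta}\gamma\log\frac1\eps,\qquad\cP=\{|q|\le t_-\}.
\]

\begin{prop}\label{ploss}
If $\eps\ll_\theta1$, then $t_-<T_*<t_+$. Moreover, there is $c>0$ such that for $t\le T_*$,
\begin{equation}\label{small}
|u|\lesssim\eps^{\theta/2}m\quad\text{in }\cP,\qquad u_-\lesssim\eps^cm\quad\text{everywhere}.
\end{equation}
\end{prop}
\begin{proof}
Let $T=\min\{T_*,t_+\}$. Write $\bar v=\bar v^+-\bar v^-$, where $\bar v^\pm$ is given by \eqref{vbar} with $G_\pm$ in place of the factor $G$. On $\{\pm G>0\}$ we have $a\le\eps(\gamma_\pm+o(1))$. For each $\theta'>0$ there is a fixed open set of $(p,\omega)$ on which $GA^2\gtrsim\eps^2$ and $a\ge\eps(\gamma-\theta')$. Therefore
\begin{equation}\label{vpm}
\bar v^\pm\lesssim\eps^2t^{-1+\eps(\gamma_\pm+o(1))}\log\frac{2t}{|q|},\qquad\bar v^+\gtrsim_{\theta'}\eps^2t^{-1}|q|^{\eps(\gamma-\theta')}.
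\end{equation}
Note also that $\cE\lesssim\eps m$.

In $\cP$ we have $\eps^2t^{\eps(\gamma+o(1))}\le\eps^{\theta/2}(t/|q|)^{C\eps}$, so $|v|\lesssim\eps^{\theta/2}m$. By \eqref{duh} and Lemma \ref{labs}(a), we get the first bound in \eqref{small} and $|u-v|\lesssim1/t$. For $t\le e^{1/\eps}$ we have $|v|\lesssim\eps m$, and the same lemma gives $|u-v|\lesssim\eps^3/t$. Together with \eqref{vest}, this shows that $|u|\lesssim\eps t^{-1+\delta/2}$ in $\cP$. By \eqref{Tstar}, $T_*>t_-$.

If $\theta$ is small, then $(2+\theta)\gamma_-<2\gamma$. So $v_-\lesssim\eps^cm$ for $t\le T$. Since $u_-\le v_-+\Bi(u_-^3)$, Lemma \ref{labs}(a) gives the second bound in \eqref{small}. Hence
\[
u\ge\bar v^+-C\eps^cm+\Bi(u_+^3).
\]
Suppose that $T=t_+$, and consider the backward cone with vertex $(t_+,0)$ and height $t_+/4$. There $|q|\ge t_+/2$ and $m\lesssim1/t_+$. Taking $\theta'$ small in \eqref{vpm}, we see that \eqref{keller} holds in this cone with $y=\eps^{-\theta/2}/t_+$. Since $2/y<t_+/4$, this is a contradiction.
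\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}(i)]
Take $T_\eps=T_*$. As $\theta$ is arbitrary, \eqref{life} holds. The lower bound on $u$ is \eqref{Tstar}, since $M\eps\ge T_*^{-\delta/2}$.

It remains to study the condition $\gamma_+\ne\gamma_-$. It is open, because $\gamma_\pm$ depend continuously on the data. For nonzero data, $F_0$ is nonzero and compactly supported. The set $\{G\ne0\}$ is dense in $\Sp$, as $G$ is a polynomial. Hence $\gamma>0$. In particular, $\gamma_+\ne\gamma_-$ if $G$ does not change sign.

Now let $\gamma_+=\gamma_->0$, with $\gamma_+$ attained at $(q_0,\omega_0)$. Consider the data
\[
\psi_0=k^{-2}\psi(x)\cos\big(k(\omega_0\cdot x-q_0)\big),\qquad\psi_1=-\omega_0\cdot\nabla\psi_0,
\]
posed at $t=0$, where $\psi\in C_c^\infty$ has negative integral over the plane $\omega_0\cdot x=q_0$. Their radiation field $F$ satisfies $\pa_qF=-\frac1{4\pi}(1+\omega\cdot\omega_0)\pa_q^2\mathcal R\psi_0$, where $\mathcal R$ is the Radon transform \cite[Section 6.2]{horm}. As $k\to\infty$, $\pa_qF$ has a negative limit at $(q_0,\omega_0)$. By nonstationary phase, it tends to $0$ uniformly for $\omega$ away from $\omega_0$. For a fixed large $k$, adding any positive multiple of $(\psi_0,\psi_1)$ to the data therefore makes $\gamma_+>\gamma_-$. This proves density.
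\end{proof}

\section{Blowup}\label{sblow}

We keep the setting of Section \ref{sloss}, and assume in addition that $G\ge0$. Let $T=T_*$ and $\cW=\{|q|\ge t_-/8\}$. Since $t_-\ge T^{1-\theta}$, both $t$ and $|q|$ lie in $[T^{1-2\theta},T]$ on $\cW\cap\{t\le T\}$. For small $\eps$, any factor $\eps^{-C}$ or $t^{C\eps}$ is at most $T^\theta$. The constants multiplying $\theta$ in the exponents below are absolute, and we take $\theta\ll\delta$.

\subsection{Monotonicity along the conformal field}
We first separate off the contribution of $\cP$. By \eqref{duh}, \eqref{vest}, \eqref{small} and Lemma \ref{labs}(b), an induction on $|I|$ gives
\begin{equation}\label{Preg}
|Z^{\le10}u|\lesssim t^{-1+C\eps}\qquad\text{in }\cP.
\end{equation}
Indeed, $\wh Z^I(u^3)$ equals $3u^2Z^Iu$ plus products of lower order derivatives, and these are $O(m^2t^{-1+C\eps})$.

Let $\zeta$ be a smooth function of $\tau^2/(t\,t_-)$ with values in $[0,1]$, equal to $0$ below $1/2$ and to $1$ above $1$. Then $|Z^I\zeta|\lesssim1$, $\zeta$ is supported in $|q|\ge t_-/4$, and $1-\zeta$ is supported in $\cP$. Write
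\begin{equation}\label{split}
u=v_1+\Bi(\zeta u^3),\qquad v_1=v+\Bi\big((1-\zeta)u^3\big).
\end{equation}
By \eqref{Preg} and \eqref{john2}, $|Z^{\le10}v_1|\lesssim t^{-1+C\eps}$. Hence
\begin{equation}\label{v1}
|\pa^kv_1|\le T^{-1-k+C\theta}\qquad\text{in }\cW,\quad k\le10.
\end{equation}

\begin{lem}\label{lpos}
In $\cW\cap\{t\le T\}$ we have $u\ge0$, $\wh Ku\ge0$ and $\Delta u\ge-T^{-3+C\theta}\wh Ku$.
\end{lem}
\begin{proof}
Since $G\ge0$, both $\bar v$ and $\wh K\bar v$ are nonnegative everywhere. In $\cW$ we have $\bar v\gtrsim\eps^2/t$ and $\wh K\bar v\gtrsim\eps^2|q|/t$, by \eqref{vpm} and Proposition \ref{pint}. These are much larger than $\cE$ and $t\cE$, respectively.

By \eqref{err} and \eqref{small}, $u_-\le C\cE+\Bi(C\eps^{2c}m^2u_-)$. Lemma \ref{labs}(b) gives $u_-\lesssim\cE$. Thus $u\ge\bar v-C\cE$, which is positive in $\cW$.

Let $z=\wh Ku$. Since $\square\wh K=(K+6t)\square$, we have $\square\wh K(u-v)=3u^2z$. The data of $\wh K(u-v)$ are $O(\eps^3)$ and produce a free wave supported in $|q|\le3R$. Hence
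\begin{equation}\label{zeq}
z\ge\wh K\bar v-Ct\cE+\Bi(3u^2z).
\end{equation}
In $\cP$, \eqref{small} and Lemma \ref{labs}(b) give $z_-\lesssim t\cE$. So $\Bi(1_\cP u^2z_-)\lesssim t\cE$ everywhere. On $\cW$, \eqref{zeq} now gives $z\ge T^{-C\theta}-\Bi(3\cdot1_{\cP^c}u^2z_-)$. Since $\cP^c\subset\cW$, Gronwall's inequality shows that $z_-=0$ on $\cW$. Returning to \eqref{zeq}, we obtain
\[
z\ge T^{-C\theta}+\Bi(3\zeta u^2z)\qquad\text{in }\cW.
\]

Finally, apply $\Delta$ to \eqref{split}. We have $\Delta(u^3)=3u^2\Delta u+6u|\nabla u|^2$, and the last term is nonnegative in $\cW$. The commutator $[\Delta,\zeta]u^3$ is supported in $\cP\cap\cW$, where it is $O(T^{-5+C\theta})$ by \eqref{Preg}. With \eqref{v1}, this gives
\[
\Delta u\ge-T^{-3+C\theta}+\Bi(3\zeta u^2\Delta u)\qquad\text{in }\cW.
\]
So $\phi=\Delta u+T^{-3+C'\theta}z$ satisfies $\phi\ge\Bi(3\zeta u^2\phi)$ in $\cW$ for a suitable $C'$. By Gronwall's inequality, $\phi\ge0$.
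\end{proof}

\subsection{The rate of growth}
Let $\Lambda(t)=\max_xu(t,x)$ for $t_-\le t\le T$. As a maximum of smooth functions, $\Lambda$ is semiconvex. Thus the singular part of $\Lambda''$ is nonnegative. For almost every $t$ we have $\Lambda'=u_t$ and $\Lambda''\ge u_{tt}$ at any maximum point.

We will use the following observation. Suppose that $\Lambda>0$, that $\Lambda'\ge0$ initially, and that
\begin{equation}\label{ode}
\Lambda''\ge0.99\Lambda^3\qquad\text{whenever }0\le\Lambda'\le\Lambda^2.
\end{equation}
Then $\Lambda$ is increasing, and $X=\Lambda'/\Lambda^2$ satisfies $dX^2/d\log\Lambda\ge1.98-4X^2$ whenever $X\le1$. So $X\ge0.7$ once $\Lambda$ has grown by a large absolute factor, and this inequality persists afterwards.

\begin{lem}\label{lrate}
There is $t_0\in(t_-,T)$ such that $\Lambda_0:=\Lambda(t_0)=T^{-1+C\theta}$, with $C\ge3$, and the following hold. On $[t_0,T]$ we have $\Lambda'\ge0.7\Lambda^2$, and $|u|\le T^{-\theta}\Lambda_0$ in $\cP$. Moreover,
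\begin{equation}\label{data}
\norm{\pa\nabla^ku(t_0)}_{L^2(\cW)}\le T^{-k-1/2+C'\theta},\qquad k\le6.
\end{equation}
\end{lem}
\begin{proof}
Let $\nu=T^{-1+C\theta}$ with $C$ large. By \eqref{Preg}, $|u|\le\nu$ in $\cP\cap\{t\geq t_-/8\}$. In particular $\Lambda(t_-)\le\nu$. If $\Lambda>\nu$, the maximum is attained outside $\cP$. At a maximum point, $\wh Ku=(t^2+r^2)u_t+2tu$. Since $u_{tt}=\Delta u+u^3+\cQ$, Lemma \ref{lpos} and \eqref{vest} give
\[
\Lambda''\ge\Lambda^3-\nu|\Lambda'|-\nu^2\Lambda-\nu^3.
\]
Thus \eqref{ode} holds for $\Lambda\ge10^3\nu$. By \eqref{Tstar} and \eqref{small}, $\Lambda(T)=M\eps T^{-1+\delta}\gg T^\theta\nu$. Let $t_0$ be the first time at which $\Lambda=T^\theta\nu$. The observation above, applied from the first time at which $\Lambda=10^3\nu$, gives $\Lambda'\ge0.7\Lambda^2$ on $[t_0,T]$.

For $t\le t_0$ we have $0\le u\le\Lambda_0$ in $\cW$. For $t\ge t_-/4$, the section of $\cW$ is a ball of radius between $T^{1-2\theta}$ and $T$. Moser's inequality on this ball gives
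\[
\norm{\nabla^k(\zeta u^3)}\le T^{-2+C\theta}\sum_{j\le k}T^{j-k}\norm{\nabla^ju}_{L^2(\cW)}.
\]
Now \eqref{data}, at all times up to $t_0$, follows by induction on $k$ from \eqref{split}, \eqref{v1} and the energy estimate for $\square$.
\end{proof}

\subsection{Beyond the time $T$}
The estimates of Section \ref{scone} are not available for $t>T$. We continue with a local argument, whose constants depend only on the equation. For $t_0\le t\le t_0+2/\Lambda_0$, define
\begin{align*}
B_t&=\{r\le t_0-t_-/3-2(t-t_0)\},\\
\Sigma_t&=B_t\cap\{r\ge t_0-t_-+2(t-t_0)\}.
\end{align*}
Note that $1/\Lambda_0\ll t_-$. Backward light cones starting in $B_t$ or $\Sigma_t$ stay in the corresponding sets at earlier times. Put
\[
\Lambda=\max_{B_t}u,\qquad y_0=\max\Big\{\max_{B_t}u_-,\ \max_{\Sigma_t}|u|\Big\},\qquad y_2=\max_{B_t}(\Delta u)_-.
\]
By Lemma \ref{lrate}, $T-t_0\le2/\Lambda_0$. For $t\le T$ this $\Lambda$ agrees with the previous one, and $y_0\le T^{-\theta}\Lambda_0$.

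\begin{prop}\label{pblow}
For each small $\sigma>0$ there is $\delta_0>0$, depending only on $\sigma$ and the equation, such that for $\eps\ll1$ the following holds. As long as $t\ge t_0$, the solution is smooth and $\Lambda\le\delta_0$, we have
\begin{equation}\label{H}
\Lambda'\ge\tfrac23\Lambda^2,\qquad y_0\le\sigma\Lambda.
\end{equation}
For $t\ge T$ we also have $y_2\lesssim\sigma\Lambda^3$, and $|\pa^ku|\lesssim\Lambda^{1+k}$ on $B_t$ for $k\le2$.
\end{prop}
\begin{proof}
We assume \eqref{H} on an interval starting at $t_0$ and improve it. For $t\le T$ the improvement is given by Lemmas \ref{lpos} and \ref{lrate}. By \eqref{H}, we have $|u|\le\Lambda$ on $B_t$, and $\Lambda(t')^{-1}\ge\Lambda(t)^{-1}+\frac23(t-t')$ for $t'\le t$. Hence $t-t_0\le3/(2\Lambda_0)$, and for $k>0$,
\begin{equation}\label{ints}
\int_{t_0}^t\Lambda^{k+1}dt'\le\frac3{2k}\Lambda(t)^k,\qquad\int_{t_0}^t(t-t')\Lambda^{k+2}dt'\le\frac9{4k(k+1)}\Lambda(t)^k.
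\end{equation}

\emph{Step 1: derivatives.} Define the scale-invariant norms
\[
e_k(t)=\Lambda^{-k-1/2}\sup_{x\in B_t}\norm{\pa\nabla^ku(t)}_{L^2(B_t\cap B(x,1/\Lambda))},\qquad e=1+\sum_{k\le6}e_k.
\]
By \eqref{data}, $e(t_0)\le D:=T^{C\theta}$. Put $\cD(t)=1+D(\Lambda_0/\Lambda)^{1/4}$. Since $D^2\Lambda_0^{1/2}\to0$, we have $\Lambda\cD^2\lesssim\delta_0$. We claim that $e\lesssim\cD$.

While $\Lambda e$ is small, Sobolev's inequality and the equation give
\begin{equation}\label{sob}
|\pa^j\nabla^ku|\lesssim\Lambda^{1+j+k}e\quad\text{on }B_t,\qquad j\le2,\quad j+k\le5,
\end{equation}
and the speed of propagation is less than $2$. Apply $\nabla^k$ to \eqref{qwe}. Use the energy inequality in the backward cone of slope $2$ which ends at $B_t\cap B(x,1/\Lambda(t))$, intersected with the sets $B_{t'}$. Its section at time $t'$ has radius at most $3/\Lambda(t')$, so it is covered by a bounded number of the balls defining $e_k(t')$. On each of these balls, Moser's inequality gives
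\[
\norm{\nabla^k(u^3)}_{L^2}\lesssim\Lambda^{k+3/2}\Big(1+\sum_{j<k}e_j\Big).
\]
Every other nonlinear term in \eqref{taylor} scales with at least one more power of $\Lambda$. By \eqref{sob}, these terms, the commutators with $\wt g$, and the terms involving $\pa\wt g$ contribute $O(\Lambda^{k+5/2}e^2)$. Therefore
\[
\Lambda^{k+1/2}e_k(t)\lesssim D\Lambda_0^{k+1/2}+\int_{t_0}^t\Lambda^{k+3/2}\Big(1+\sum_{j<k}e_j+\Lambda e^2\Big)dt'.
\]
If $e\le C_1\cD$ and $\delta_0$ is small depending on $C_1$, then $\Lambda e^2\le\cD$. By \eqref{ints} and induction on $k$, we get $e\le C\cD$ with $C$ independent of $C_1$. The claim follows by continuity. By \eqref{sob},
\[
|\cQ|\lesssim\Lambda^4\cD^2\lesssim\delta_0\Lambda^3,\qquad|\Delta\cQ|\lesssim\Lambda^6\cD^2\le\delta_0\Lambda^5\cD^2.
\]

\emph{Step 2: the bounds on $y_0$ and $y_2$.} Apply Kirchhoff's formula from time $t_0$ to
\[
\square u=u^3+\cQ,\qquad\square\Delta u=3u^2\Delta u+6u|\nabla u|^2+\Delta\cQ.
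\]
By \eqref{sob}, the free parts are $O(D\Lambda_0)$ and $O(D\Lambda_0^3)$. The first equation and \eqref{ints} give
\[
y_0\lesssim D\Lambda_0+(\sigma^3+\delta_0)\Lambda.
\]
In the second equation, $6u|\nabla u|^2\ge-C\sigma\Lambda^5\cD^2$. So
\[
y_2(t)\le CD\Lambda_0^3+\int_{t_0}^t(t-t')\Big(3\Lambda^2y_2+C(\sigma+\delta_0)\big(\Lambda^5+D^2\Lambda_0^{1/2}\Lambda^{9/2}\big)\Big)dt'.
\]
By \eqref{ints}, the operator $y\mapsto\int(t-t')3\Lambda^2y\,dt'$ maps $\Lambda^3$ to at most $\frac{27}{48}\Lambda^3$, and $\Lambda^{5/2}$ to at most $\frac{27}{35}\Lambda^{5/2}$. Both factors are less than $1$. Hence
\[
y_2\lesssim(\sigma+\delta_0)\Lambda^3+D^2\Lambda_0^{1/2}\Lambda^{5/2}.
\]

\emph{Step 3: conclusion.} For $t\ge T$ we have $\Lambda\ge M\eps T^{-1+\delta}$. Since $\theta\ll\delta$, the quantity $D^2(\Lambda_0/\Lambda)^{1/2}$ tends to $0$ with $\eps$. Taking $\delta_0\ll\sigma\ll1$, we get $\cD\le2$, $y_0\le\sigma\Lambda/2$ and $y_2\lesssim\sigma\Lambda^3$. The maximum of $u$ is attained outside $\Sigma_t$, so locally in time $\Lambda$ is a maximum over a fixed ball. At a maximum point,
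\[
u_{tt}\ge\Lambda^3-y_2-|\cQ|\ge0.99\Lambda^3.
\]
Thus \eqref{ode} holds, and $\Lambda'\ge0.7\Lambda^2$ persists. This improves \eqref{H}.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{thm2}(ii)]
We saw in Section \ref{sloss} that $\gamma_+\ne\gamma_-$ for all nonzero data. Fix a small $\sigma$. The inequality $\Lambda'\ge\frac23\Lambda^2$ cannot hold for longer than $3/(2\Lambda_0)$. By Proposition \ref{pblow}, before time $2T$ either the solution ceases to be smooth or it reaches the value $\delta_0$. So $T_*\le T_\eps\le2T_*$, and \eqref{life} follows from Proposition \ref{ploss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For \eqref{example} we have $G\equiv c_0$, $G_3\equiv F_2\equiv0$ and $\lambda=1$. So the weak null condition holds, and all of the above applies. Here $\cQ=-c_0b(u)\Delta u$. In the proof of Proposition \ref{pblow}, the smallness of $\delta_0$ served only to control $\cQ$ and $\wt g$. For bounded $\Lambda$, each of these terms now carries the factor $c_0$. Hence, given $\sigma$, the proposition holds in the range $\Lambda\le10$, provided $c_0$ is small depending on $\sigma$ and $b$.

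Suppose that the solution is smooth up to time $3T$. Then $\Lambda(t_1)=10$ for some $t_1\le2T$. Let $x_1$ be a maximum point. In $B_t$, for $t$ close to and at most $t_1$, the first and second derivatives of $u$ are bounded by an absolute constant. At time $t_1$ we have $u\le10$ and $\Delta u\ge-C\sigma$ on $B(x_1,2)$, and $u(t_1,x_1)=10$. By the mean value inequality, the nonnegative function $10-u$ has mean $O(\sigma)$ on this ball. Therefore, as $\sigma\to0$,
\[
|u-10|+|\nabla u|=o(1)\qquad\text{on }B(x_1,1).
\]
For small $s>0$, \eqref{H} gives $u(t_1-s,x)\le\Lambda(t_1-s)\le10-s$. By Taylor's formula, $s\,u_t(t_1,x)\ge s-Cs^2-o(1)$ on $B(x_1,1)$. So $u_t\ge0$ there if $\sigma$ is a small enough absolute constant.

It follows that the free evolution of the data at time $t_1$ is at least $9$ in the cone $\{|x-x_1|\le1-(t-t_1)\}$. As long as $u\ge1$ in this cone, we have $b(u)=0$ and the equation reads $\square u=u^3$. By continuity, \eqref{keller} holds with $y=9$ throughout the cone. Since $2/9<1$, this is a contradiction. The lifespan thus lies between $T_*$ and $3T_*$, and \eqref{life} follows.
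\end{proof}

\begin{thebibliography}{99}

\bibitem{alin01} S.~Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001), 597--618.

\bibitem{alin} S.~Alinhac, \emph{An example of blowup at infinity for a quasilinear wave equation}, Ast\'erisque 284 (2003), 1--91.

\bibitem{cf} L.~Caffarelli and A.~Friedman, \emph{The blow-up boundary for nonlinear wave equations}, Trans. Amer. Math. Soc. 297 (1986), 223--241.

\bibitem{chri} D.~Christodoulou, \emph{Global solutions of nonlinear hyperbolic equations for small initial data}, Comm. Pure Appl. Math. 39 (1986), 267--282.

\bibitem{dp} Y.~Deng and F.~Pusateri, \emph{On the global behavior of weak null quasilinear wave equations}, Comm. Pure Appl. Math. 73 (2020), 1035--1099.

\bibitem{dly} B.~Ding, Y.~Liu and H.~Yin, \emph{The small data solutions of general 3D quasilinear wave equations. I}, SIAM J. Math. Anal. 47 (2015), 4192--4228.

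\bibitem{horm} L.~H\"ormander, \emph{Lectures on Nonlinear Hyperbolic Differential Equations}, Springer, 1997.

\bibitem{john} F.~John, \emph{Blow-up for quasilinear wave equations in three space dimensions}, Comm. Pure Appl. Math. 34 (1981), 29--51.

\bibitem{jk} F.~John and S.~Klainerman, \emph{Almost global existence to nonlinear wave equations in three space dimensions}, Comm. Pure Appl. Math. 37 (1984), 443--455.

\bibitem{jorg} K.~J\"orgens, \emph{Das Anfangswertproblem im Grossen f\"ur eine Klasse nichtlinearer Wellengleichungen}, Math. Z. 77 (1961), 295--308.

\bibitem{kadar} I.~Kadar, \emph{Small data nonlinear wave equation numerology: the role of asymptotics}, arXiv:2302.07312.

\bibitem{keir} J.~Keir, \emph{The weak null condition and global existence using the $p$-weighted energy method}, arXiv:1808.09982.

\bibitem{keir2} J.~Keir, \emph{Global existence for systems of nonlinear wave equations with bounded, stable asymptotic systems}, arXiv:1906.01649.

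\bibitem{kell} J.~B.~Keller, \emph{On solutions of nonlinear wave equations}, Comm. Pure Appl. Math. 10 (1957), 523--530.

\bibitem{klai} S.~Klainerman, \emph{The null condition and global existence to nonlinear wave equations}, Lectures in Appl. Math. 23, Amer. Math. Soc., 1986, 293--326.

\bibitem{lind90} H.~Lindblad, \emph{On the lifespan of solutions of nonlinear wave equations with small initial data}, Comm. Pure Appl. Math. 43 (1990), 445--472.

\bibitem{lind92} H.~Lindblad, \emph{Global solutions of nonlinear wave equations}, Comm. Pure Appl. Math. 45 (1992), 1063--1096.

\bibitem{lind} H.~Lindblad, \emph{Global solutions of quasilinear wave equations}, Amer. J. Math. 130 (2008), 115--157.

\bibitem{lr1} H.~Lindblad and I.~Rodnianski, \emph{The weak null condition for Einstein's equations}, C. R. Math. Acad. Sci. Paris 336 (2003), 901--906.

\bibitem{lr2} H.~Lindblad and I.~Rodnianski, \emph{Global existence for the Einstein vacuum equations in wave coordinates}, Comm. Math. Phys. 256 (2005), 43--110.

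\bibitem{loy} J.~Luk, S.-J.~Oh and D.~Yu, \emph{Late-time tail for a scalar quasilinear wave equation satisfying the weak null condition}, preprint.

\bibitem{yu1} D.~Yu, \emph{Modified wave operators for a scalar quasilinear wave equation satisfying the weak null condition}, Comm. Math. Phys. 382 (2021), 1961--2013; arXiv:2002.05355.

\bibitem{yu2} D.~Yu, \emph{Asymptotic completeness for a scalar quasilinear wave equation satisfying the weak null condition}, arXiv:2105.11573.

\bibitem{yu3} D.~Yu, \emph{Timelike asymptotics for global solutions to a scalar quasilinear wave equation satisfying the weak null condition}, arXiv:2407.19416.

\end{thebibliography}

\end{document}
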